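\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\def\R{\mathbb{R}}
\def\epsilon{\varepsilon}
\newtheorem{theo}{\bf Theorem}[section]
\newtheorem{lem}[theo]{\bf Lemma}
\newtheorem{pro}[theo]{\bf Proposition}
\newtheorem{rem}[theo]{\bf Remark}
\numberwithin{equation}{section}

\begin{document}
\title{\bf Convergence of bounded solutions of semilinear parabolic and elliptic equations in half- and quarter-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every bounded nonnegative solution of $u_t=\Delta u+f(u)$ in a half-space, with zero Dirichlet condition, converges locally uniformly to a single one-dimensional steady state. The dimension and the initial datum are arbitrary. The class of nonlinearities contains the KPP and bistable ones and, more generally, a generic $C^1$ function with $f(0)\ge0$. In the whole space such a statement is false, even in dimension one. We also show that a bounded nonnegative entire solution is either one of these steady states or a connection from one of them to a strictly larger one, and we obtain the convergence at infinity of the solutions of elliptic equations with a drift in a quarter-space. The main ingredient is a new Liouville type theorem for entire solutions.
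\end{abstract}

\section{Introduction}\label{intro}

Let $N\ge1$ and $H=\{x=(x',x_N)\in\R^{N-1}\times\R\ |\ x_N>0\}$. We are interested in the large time behavior of the solutions of
\begin{equation}\label{eq}
u_t=\Delta u+f(u)\ \hbox{ in }H,\qquad u=0\ \hbox{ on }\partial H.
\end{equation}
Throughout the paper, $f:\R_+=[0,+\infty)\to\R$ is locally Lipschitz-continuous and $f(0)\ge0$. Solutions are always classical, continuous up to $\partial H$, nonnegative and bounded. A solution is {\it entire} if it is defined for all $t\in\R$.

The one-dimensional steady states are easy to list. Set $F(s)=\int_0^sf$ and
$$Z_f=\big\{z\ge0\ \big|\ f(z)=0\hbox{ and }F(s)<F(z)\hbox{ for all }s\in[0,z)\big\}.$$
By \cite[Lemma~4.1 and its proof]{eh}, the bounded nonnegative solutions of $V''+f(V)=0$ in $\R_+$ with $V(0)=0$ form a family $(V_z)_{z\in Z_f}$, where
\begin{equation}\label{Vz}
V_z(+\infty)=z,\qquad\tfrac12(V_z')^2+F(V_z)=F(z),
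\end{equation}
$V_z'>0$ if $z>0$, and $V_0=0$.

Berestycki, Caffarelli and Nirenberg \cite{bcn1,bcn2} conjectured that (\ref{eq}) has no other bounded positive steady state. Efendiev and Hamel \cite{eh} proved this for a class of nonnegative functions $f$. They used such Liouville type results to show that solutions in a quarter-space converge to one profile $V_z$ as $x_1\to+\infty$, with $x_1$ in the role of time. Proofs of the conjecture in all dimensions have just been given in \cite{p1,p2}. We address the dynamical question behind these results: do the profiles $V_z$ also attract all the time-dependent solutions?

The knowledge of the steady states does not settle this question, because solutions which do not decay in space have no finite energy. In $\R^N$, convergence is known for decaying or compactly supported data under various assumptions \cite{bjp,dm,dp}. For bounded data it fails. For bistable $f$ and $N=1$, the $\omega$-limit set may even contain non-stationary solutions \cite{er,po}. The general result of Gallay and Slijep\v{c}evi\'c \cite{gs} is that it contains at least one steady state if $N\le2$. In the half-space, spreading and traveling waves were studied in \cite{bg,bgkm}. To our knowledge, no convergence theorem covering all bounded data was available for bistable equations in $H$ in arbitrary dimension.

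Our assumption is the following.

\medskip
\noindent{\bf (A)} {\it Each $z\in Z_f$ satisfies at least one of the three conditions}
\begin{align}
&\liminf_{s\to z^+}\frac{f(s)}{s-z}>0,\label{h1}\\
&F(s)\le F(z)\ \hbox{ for all }s\ge z,\label{h2}\\
&f\in C^1(\R_+),\quad f'(z)<0,\quad F(\zeta)\ne F(z)\ \hbox{ for every zero }\zeta>z\hbox{ of }f.\label{h3}
\end{align}

Assumption (A) holds for every $C^1$ function whose zeroes are simple and have distinct values of $F$, which is a generic property. It holds for the two classes considered in \cite{eh}, for $f(s)=s(1-s)(s-\theta)$ with any $\theta\in(0,1)$, and for $f(s)=s^p-s$ with any $p>1$. The zeroes outside $Z_f$ may be degenerate or non-isolated.

\begin{theo}\label{th1}
Let $N\ge1$, assume {\rm(A)}, and let $u$ be any bounded nonnegative solution of $(\ref{eq})$ for $t>0$. Then there is $z\in Z_f$ such that
$$u(t,x)\to V_z(x_N)\ \hbox{ as }t\to+\infty\hbox{ in }C^2_{loc}(\overline H).$$
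If $u\ge V_z$, and in particular if $z=0$, the convergence is uniform in every strip $\R^{N-1}\times[0,B]$.
\end{theo}

Nothing is assumed about the behavior of the initial datum at infinity. For the cubic nonlinearity with $\theta<1/2$, for instance, there is a strict alternative: either $u\to V_1$, or $u\to0$ uniformly in strips. None of the ground states and unstable patterns that exist in $\R^N$ can stay near the boundary, or keep coming back to it.

The second result describes the entire solutions.

\begin{theo}\label{th2}
Let $N\ge1$, assume {\rm(A)}, and let $w$ be a bounded nonnegative entire solution of $(\ref{eq})$. Then there are $z^-\le z^+$ in $Z_f$ such that $w\ge V_{z^-}$ and
$$w(t,x)\to V_{z^\pm}(x_N)\ \hbox{ as }t\to\pm\infty\hbox{ in }C^2_{loc}(\overline H).$$
If $z^-=z^+$, then $w\equiv V_{z^-}$.
\end{theo}

The case $z^-<z^+$ does occur, as the waves traveling along $\partial H$ in \cite{bg,bgkm} show. When $Z_f=\{0\}$, Theorem~\ref{th2} is a nonexistence result. Thus $u_t=\Delta u-u+u^p$ has no positive bounded entire solution in $H$, for any $p>1$ and any $N$. The half-space theorem of Pol\'a\v{c}ik, Quittner and Souplet \cite{pqs} reduces such a statement to nonexistence in $\R^{N-1}$, which fails for this equation.

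Lastly, we return to the quarter-space $\Omega=(0,+\infty)\times\R^{N-2}\times(0,+\infty)$ of \cite{eh}, and add a drift:
\begin{equation}\label{eqc}
\Delta u-c\,\partial_{x_1}u+f(u)=0\ \hbox{ in }\Omega,\qquad u=0\ \hbox{ on }\{x_1>0,\ x_N=0\}.
\end{equation}

\begin{theo}\label{th3}
Let $N\ge2$, $c\in\R$, assume {\rm(A)}, and let $u$ be any bounded nonnegative solution of $(\ref{eqc})$. Then there is $z\in Z_f$ such that $u(x+he_1)\to V_z(x_N)$ in $C^2_{loc}(\overline H)$ as $h\to+\infty$.
\end{theo}

No condition is imposed at $x_1=0$. For $c=0$, the conclusion follows from the classification of steady states, as in \cite{eh}. For $c\ne0$, the limiting problem in $H$ may have solutions which are not one-dimensional, namely traveling waves, and that argument does not apply.

The main difficulty is to exclude, under (\ref{h3}), entire solutions which rise above $V_z$ without ever launching an invasion by a larger state. We average such a solution in space and time against a slowly varying weight. Monotonicity in $x_N$ improves the usual bound on the dissipation, so much so that the solution is almost frozen near a typical point for longer than an unstable state could survive. It is thus close to a stable steady state there, and a balance of forces in the direction $x_N$ rules this out. Localized energy estimates of this kind go back to \cite{gs}. The use of the Sternberg--Zumbrun inequality on the set where a solution is far from the stable zeroes is inspired by the elliptic work of Liu, Wang, Wei and Wu \cite{lwww}.

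\begin{rem}{\rm We do not know whether (A) can be dropped. It leaves out, for instance, ignition nonlinearities and $f(s)=s^p$. For steady states it is not needed, by \cite{p1,p2}. These two papers are not used below.}
\end{rem}

\section{The PDE approach}\label{sec2}

In this section we state the Liouville type theorem and deduce Theorems~\ref{th1} and~\ref{th3} from it. By parabolic estimates, a solution of (\ref{eq}) is uniformly bounded in $C^{1+\beta/2,2+\beta}$ up to $\partial H$, for $\beta\in(0,1)$, away from its initial time. Limits of translates are understood along subsequences, locally uniformly together with $u_t$, $\nabla u$ and $D^2u$.

\subsection{Problem (\ref{eq}) in the half-space}

We call {\it seed} a function $v\in C^2(\overline B)$, where $B$ is a ball with $\overline B\subset H$, such that
$$\Delta v+f(v)\ge0\hbox{ and }v>0\hbox{ in }B,\qquad v=0\hbox{ on }\partial B.$$
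It is extended by $0$ outside $B$. We write $v\prec g$ if $v<g$ in $\overline B$.

\begin{theo}\label{liouville}
Let $z\in Z_f$ satisfy $(\ref{h1})$, $(\ref{h2})$ or $(\ref{h3})$, and let $w\ge V_z$ be a bounded entire solution of $(\ref{eq})$. Then either $w\equiv V_z$, or there are a time $t_0$ and a seed $v$ such that $\max v>z$ and $v\prec w(t_0,\cdot)$.
\end{theo}

The proof is given in Section~\ref{sec3}. The next lemma explains the role of the seeds. We denote by $S(t)v$ the solution of (\ref{eq}) with initial datum $v$.

\begin{lem}\label{spread}
Let $v$ be a seed or the function $0$, and assume that $v\le u(t_0,\cdot)$ for some bounded solution $u$ defined for $t\ge t_0$. Then $S(t)v$ converges locally uniformly to $V_{\zeta(v)}$ as $t\to+\infty$, for some $\zeta(v)\in Z_f$. If $v$ is a seed, then $v(\cdot-y)\prec V_{\zeta(v)}$ for all $y\in\partial H$, and in particular $\zeta(v)>\max v$.
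\end{lem}

\noindent{\bf Proof.} Since $f(0)\ge0$, $v$ is a weak subsolution. Hence $S(t)v$ is nondecreasing in $t$. It is bounded by $\sup u$, so it converges to a steady state $U\ge v$. If $v=0$, then $U$ depends on $x_N$ only.

If $v$ is a seed, then $U>0$ in $H$. By the strong maximum principle, a horizontal translate of $v$ which is below $U$ cannot touch $U$ in its closed ball. Sliding $v$, we get $v(\cdot-y)\prec U$ for all $y\in\partial H$. By comparison, $U(\cdot-y)\le U$ for all such $y$, and again $U$ depends on $x_N$ only.\hfill$\Box$

\medskip
We shall also use the following consequence of the definition of $Z_f$ and of $V_z'(0)=\sqrt{2F(z)}$:
\begin{equation}\label{closed}
\hbox{if }z_k\in Z_f\hbox{ and }z_k\nearrow z<+\infty,\hbox{ then }z\in Z_f\hbox{ and }V_{z_k}\to V_z\hbox{ locally uniformly.}
\end{equation}

\begin{pro}\label{criterion}
Assume {\rm(A)}. Let $\mathcal L$ be a nonempty, uniformly bounded family of entire solutions with the following property:

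\smallskip
\noindent{\rm(P)} if a seed $v$ satisfies $v\prec w(t_0,\cdot)$ for some $w\in\mathcal L$ and $t_0\in\R$, then all the elements of $\mathcal L$ are larger than or equal to $V_{\zeta(v)}$.

\smallskip
\noindent Then $\mathcal L=\{V_z\}$ for some $z\in Z_f$.
\end{pro}

\noindent{\bf Proof.} An entire solution is above $S(t)0$ for all $t>0$, hence above $V_{\zeta(0)}$. By (\ref{closed}), there is a largest $z\in Z_f$ such that $w\ge V_z$ for all $w\in\mathcal L$. If some $w\in\mathcal L$ were different from $V_z$, then Theorem~\ref{liouville} and (P) would give a seed $v$ with $\zeta(v)>z$ such that all elements of $\mathcal L$ are above $V_{\zeta(v)}$. This contradicts the choice of $z$.\hfill$\Box$

\medskip
\noindent{\bf Proof of Theorem~\ref{th1}.} Let $\mathcal L$ be the set of limits of $u(\cdot+t_n,\cdot)$ with $t_n\to+\infty$. If $v\prec w(t_0,\cdot)$ for some $w\in\mathcal L$, then $v\le u(t_1,\cdot)$ for some $t_1>0$. Thus $u(t_1+t,\cdot)\ge S(t)v$, and (P) follows from Lemma~\ref{spread}. Therefore $\mathcal L=\{V_z\}$, which is the desired convergence.

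Assume now that $u\ge V_z$, and let $w$ be a limit of $u(t+t_n,x'+x_n',x_N)$, where $t_n\to+\infty$ and the $x_n'$ are arbitrary. Then $w\ge V_z$. If $w\not\equiv V_z$, Theorem~\ref{liouville} provides, after a horizontal translation, a seed $v$ with $\max v>z$ which is below $u$ at some time. Then $V_z\ge V_{\zeta(v)}$, which is impossible. Hence $w\equiv V_z$, and the convergence is uniform in strips.\hfill$\Box$

\subsection{Problem (\ref{eqc}) in the quarter-space}

\noindent{\bf Proof of Theorem~\ref{th3}.} If $U$ is a limit of $u(\cdot+h_ne_1)$ with $h_n\to+\infty$, then $w(t,x)=U(x+cte_1)$ is an entire solution of (\ref{eq}). Let $\mathcal L$ be the set of these functions $w$. It suffices to check (P).

Assume that $v\prec w(t_0,\cdot)$ for some $w\in\mathcal L$. Let $P$ be the set of large $h$ such that $u(\cdot+he_1)\ge v$ on the support of $v$. This set is unbounded from above. By Lemma~\ref{spread}, there is $T>0$ such that $v(\cdot-ye_1)\prec S(T)v$ for all $y\in[-1,1]$. We claim that, for some $h_0$,
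\begin{equation}\label{step}
h\in P,\quad h\ge h_0,\quad|y|\le1\quad\Longrightarrow\quad h+cT+y\in P.
\end{equation}
Indeed, let $h_n\in P$, $h_n\to+\infty$ and $y_n\to y\in[-1,1]$. A limit $U$ of $u(\cdot+h_ne_1)$ satisfies $U\ge v$. Hence $U(\cdot+cTe_1)\ge S(T)v$, and $v\prec U(\cdot+(cT+y)e_1)$. Thus $h_n+cT+y_n\in P$ for large $n$ along the subsequence, which proves (\ref{step}).

Every large number is a positive integer multiple of some number in $[|c|T,|c|T+1]$. If $c\ge0$, we can therefore reach any large $h$ from a fixed element of $P\cap[h_0,+\infty)$ by iterating (\ref{step}). If $c<0$, we can reach any $h\ge h_0$ from a sufficiently large element of $P$. In both cases $P$ contains a half-line. Hence every $w\in\mathcal L$ satisfies $w(t,\cdot)\ge v$ for all $t\in\R$, and then $w\ge V_{\zeta(v)}$.\hfill$\Box$

\section{Classification results for entire solutions in the half-space}\label{sec3}

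This section contains the proof of Theorem~\ref{liouville}. We fix $z\in Z_f$ and write $V=V_z$ and $w_N=\partial_{x_N}w$. We denote by $M$ an upper bound of the solutions under consideration, and by $L$ a Lipschitz constant of $f$ on $[0,M]$.

\subsection{Three lemmas, and the cases (\ref{h1}) and (\ref{h2})}

The first lemma rests on a classical variational construction, see \cite{cs} and \cite[Lemma~2.3]{eh}.

\begin{lem}\label{seeds}
If $z_1\in Z_f$ and $0\le a<z_1$, there is a seed $v$ with $a<\max v<z_1$. Consequently, if $\zeta>z$, $f(\zeta)=0$ and $F(\zeta)>F(z)$, there is a seed $v$ with $z<\max v<\zeta$.
\end{lem}

\noindent{\bf Proof.} Let $\tilde f=f$ on $[0,z_1]$, $\tilde f=f(0)$ on $(-\infty,0)$ and $\tilde f=0$ on $(z_1,+\infty)$. The function $G(s)=\int_s^{z_1}\tilde f$ is nonnegative, and it is bounded away from $0$ on $(-\infty,a]$. Let $v_r$ minimize $\int\frac12|\nabla v|^2+G(v)$ in $H^1_0(B_r)$. Then $\Delta v_r+\tilde f(v_r)=0$, and $0\le v_r<z_1$ by the maximum principle.

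The competitor $z_1\min(1,r-|x|)$ has energy $O(r^{N-1})$. A function bounded above by $a$ has energy at least a positive multiple of $r^N$. Hence $\max v_r>a$ for large $r$. Then $v_r>0$ in $B_r$, and a translate of $v_r$ is a seed.

For the second assertion, the smallest maximum point $z_1$ of $F$ on $[0,\zeta]$ belongs to $Z_f\cap(z,\zeta]$. Take $a=z$.\hfill$\Box$

\begin{lem}\label{upper}
Let $M\ge z$, $M>0$, and assume that $F\le F(z)$ on $[0,M]$. Then every entire solution $w\le M$ satisfies $w\le V$.
\end{lem}

\noindent{\bf Proof.} For $\eta>0$, let $W''+f(W)=0$, $W(0)=0$ and $W'(0)=\sqrt{2F(z)+\eta}$. As long as $W\le M$, we have $W'\ge\sqrt\eta$. So $W$ is increasing on some interval $[0,b]$ with $W(b)>M$. Extend it by $W(b)$ beyond $b$.

Let $s$ be the smallest nonnegative number such that $w\le W(x_N+s)$ in $\R\times H$. If $s>0$, some limit of translates of $w$ in $(t,x')$ touches $W(x_N+s)$ from below, necessarily at a point where $0<x_N<b-s$. By the strong maximum principle the two functions agree in that strip at earlier times. This is impossible at $x_N=0$. Thus $s=0$, and we let $\eta\to0$.\hfill$\Box$

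\medskip
The third lemma uses moving planes. For $C^1$ functions with $f(0)=0$ and $f'(0)\le0$, the monotonicity is due to \cite{pqs}.

\begin{lem}\label{mono}
Assume that $z>0$, or that $z=0$ and $(\ref{h3})$ holds. Then every bounded entire solution $w\ge V$ satisfies $w_N\ge0$.
\end{lem}

\noindent{\bf Proof.} The set $X$ of entire solutions with $V\le w\le M$ is compact and invariant under translations in $(t,x')$. For $w\in X$ and $0\le x_N\le\lambda$, set
$$w^\lambda(t,x)=w(t,x',2\lambda-x_N)-w(t,x).$$
Then $w^\lambda_t=\Delta w^\lambda+qw^\lambda$ with $|q|\le L$, and $w^\lambda\ge0$ for $x_N\in\{0,\lambda\}$. If $z=0$, fix $\delta>0$ such that $f'<0$ on $[0,\delta]$. Let $\Lambda\ge0$ be the supremum of those $\lambda$ for which $w^{\lambda'}\ge0$ for all $w\in X$ and $\lambda'\le\lambda$. Assume that $\Lambda<+\infty$.

For small $\eta>0$, let $I=[0,\Lambda+\eta]$ and $J=I\setminus(\eta,\Lambda-\eta)$. There is a concave function $g\in C^2(I)$ with $1\le g\le2$ and $g''=-2L-2$ on $J$. We claim that, if $\lambda\in(\Lambda,\Lambda+\eta)$ is close to $\Lambda$, then for all $w\in X$
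\begin{equation}\label{sign}
g''+qg<0\quad\hbox{wherever }w^\lambda<0.
\end{equation}
This is clear where $x_N\in J$. If $z=0$, it is also clear where $w\le\delta$, since $q<0$ there when $w^\lambda<0$. If the claim failed, compactness would thus give $w\in X$ and a point $(0,x)$, with $\eta\le x_N\le\Lambda-\eta$, at which $w^\Lambda=0$ and $w>0$. By the strong maximum principle, $w^\Lambda=0$ for $t\le0$, so that $w(t,x',2\Lambda)=0$ for $t\le0$. Since $f(0)\ge0$, this forces $w=0$ for $t\le0$, a contradiction.

For such $\lambda$, suppose that the infimum of $w^\lambda/g$ over all $w\in X$ and all points equals $-\theta<0$. It is attained, at a point with $0<x_N<\lambda$. At that point
$$0\ge(\partial_t-\Delta)(w^\lambda+\theta g)=-\theta(g''+qg),$$
against (\ref{sign}). Hence $w^\lambda\ge0$, which contradicts the definition of $\Lambda$. Therefore $\Lambda=+\infty$, and the lemma follows.\hfill$\Box$

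\medskip
\noindent{\bf Proof of Theorem~\ref{liouville} under (\ref{h1}) or (\ref{h2}).} Under (\ref{h2}), Lemma~\ref{upper} gives $w\equiv V$.

Assume (\ref{h1}) and $w\not\equiv V$. Let $\varphi$ be a positive principal Dirichlet eigenfunction of a large ball, extended by $0$. For small $\eta>0$, $z+\eta\varphi$ is a stationary subsolution. If $z=0$, then $w(t_0,\cdot)>0$ in $H$ for some $t_0$, and a translate of $\eta\varphi$ is the required seed.

If $z>0$, Lemma~\ref{upper} shows that $\sup w>z$. By Lemma~\ref{mono}, $W=\lim_{x_N\to+\infty}w$ is an entire solution in $\R^N$ with $W\ge z$, and $W(t_0,\cdot)>z$ for some $t_0$. Take $\eta$ so small that $z+\eta\varphi\le W(t_0,\cdot)$. The solution in $\R^N$ starting from $z+\eta\varphi$ increases to a steady state. By the sliding argument of Lemma~\ref{spread}, this steady state is a constant larger than $z$. So $f$ has a first zero $\zeta>z$, which satisfies $F(\zeta)>F(z)$, and $\liminf_{t\to+\infty}W\ge\zeta$ locally uniformly. A suitable translate of the seed given by Lemma~\ref{seeds} then lies strictly below $w$ at some time.\hfill$\Box$

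\subsection{The case (\ref{h3})}

We argue by contradiction. Assume that $w\ge V$, $w\not\equiv V$, and that
\begin{equation}\label{noseed}
\hbox{no seed $v$ with $\max v>z$ satisfies $v\prec w(t,\cdot)$ at any time $t$.}
\end{equation}
Set $\psi=w-V\ge0$ and write $p=(t,x)$ for the points of $\R\times H$. Integrals with no indicated domain are over $\R\times H$. Constants $C$ may depend on $f$, $N$ and $w$, but not on the parameter $\epsilon$ introduced in Step~2.

Fix $\delta>0$ such that $f<0$ on $(z,z+\delta]$, and set
$$A=\{p\ |\ w(p)>z+\delta\},\qquad d(p)={\rm dist}(p,A),$$
where the distance is the euclidean one in $\R^{1+N}$. By Lemma~\ref{upper}, $A\neq\emptyset$. By Lemma~\ref{mono}, $A$ is invariant under upward translations, so $d$ is nonincreasing in $x_N$.

\medskip
{\it Step 1: decay away from $A$.} We show that, for some $\mu>0$,
\begin{equation}\label{decay}
\psi+|\nabla\psi|+|D^2\psi|\le C\rho,\qquad\hbox{where }\rho=e^{-\mu d}.
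\end{equation}

First, $\psi(p_n)\to0$ whenever $d(p_n)\to+\infty$. If the heights of the $p_n$ are bounded, a limit of translates in $(t,x')$ is an entire solution between $V$ and $z+\delta$, and it equals $V$ by Lemma~\ref{upper}. If the heights tend to infinity, a limit of $w(p_n+\cdot)$ is an entire solution in $\R^N$ with values in $[z,z+\delta]$. It equals $z$, by comparison with the equation $\xi'=f(\xi)$.

Next, there are $a>0$ and $g\in C^2(\R_+)$, with $g$ and $g'$ bounded, such that
$$g\ge1,\qquad g''+f'(V)g\le-2a.$$
If $z=0$, take $g=1$. If $z>0$, choose $B$ such that $f'(V)\le f'(z)/2$ on $[B,+\infty)$. Let $\chi\ge0$ be continuous and compactly supported, with $\chi=L+1$ on $[0,B]$. Define $k$ by $k(0)=0$ and $V'(s)^2k'(s)=\int_s^{+\infty}\chi V'$. Then $k$ is nonnegative and eventually constant, and $g=1+kV'$ satisfies $g''+f'(V)g=f'(V)-\chi$, as required.

Let $\mathcal P=\partial_t-\Delta-f'(V)-a/\sup g$. Since $f\in C^1$, the first observation gives $R_0$ such that $\mathcal P\psi\le0$ and $\psi\le1$ in $\{d\ge R_0\}$. Let $p_0$ be such that $r=d(p_0)-R_0>0$. For a small $\mu_1>0$, independent of $p_0$, the function
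$$\overline\psi(p)=g(x_N)\exp\big(\mu_1\sqrt{1+|p-p_0|^2}-\mu_1r\big)$$
satisfies $\mathcal P\overline\psi\ge0$. It is above $\psi$ on the boundary of $\{|p-p_0|<r,\ x_N>0\}$, hence also inside. This gives $\psi\le Ce^{-\mu_1d}$. As $d$ is $1$-Lipschitz, interpolation with the $C^{2,\beta}$ bounds on $\psi(t,\cdot)$ yields (\ref{decay}).

\medskip
{\it Step 2: weighted estimates.} For small $\epsilon>0$, define
$$\omega(t,x)=\exp\Big(-\epsilon x_N-\epsilon^4\sqrt{1+t^2+|x'|^2}\Big),\qquad m=\int\rho\,\omega\in(0,+\infty).$$
We have no useful bound on $m$, and all estimates will be relative to it. Since $\rho$ is nondecreasing in $x_N$,
\begin{equation}\label{line}
(\rho\omega)(t,x',x_N)\le\epsilon\int_0^{+\infty}(\rho\omega)(t,x',s)\,ds.
\end{equation}
The nonnegative functions $w_N$ and $V'$ have integral at most $M$ on each vertical half-line. Moreover $\psi_N^2\le C\rho\,(w_N+V')$. Hence
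\begin{equation}\label{vertical}
\int(w_N+V')\,\rho\,\omega\le C\epsilon m,\qquad\int\psi_N^2\,\omega\le C\epsilon m.
\end{equation}

Let $E=\frac12|\nabla\psi|^2-F(w)+F(V)+f(V)\psi$. Then $|E|\le C\rho$ and $E_t={\rm div}(\psi_t\nabla\psi)-\psi_t^2$. Also $\psi_t$ is bounded and vanishes on $\partial H$, and $|\omega_t|+|\nabla_{x'}\omega|\le2\epsilon^4\omega$. Therefore
$$\int\psi_t^2\,\omega=\int E\,\omega_t-\int\psi_t\nabla\psi\cdot\nabla\omega\le C\epsilon^4m+\epsilon\int\psi_t\psi_N\,\omega.$$
Together with (\ref{vertical}), this gives
\begin{equation}\label{dissip}
\int\psi_t^2\,\omega\le C\epsilon^3m.
\end{equation}
It will be essential that the exponent in (\ref{dissip}) is larger than $2$.

Now set
$$\Theta=\tfrac12w_N^2-\tfrac12|\nabla_{x'}w|^2+F(w)-F(z).$$
By (\ref{Vz}) and (\ref{decay}), $|\Theta|\le C\rho$. On $\partial H$ we have $\Theta=\frac12(w_N^2-V'(0)^2)\ge0$, because $w\ge V$. The equation gives
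$$w_tw_N=\partial_{x_N}\Theta+{\rm div}_{x'}(w_N\nabla_{x'}w).$$
Multiplying by $\omega$ and integrating, we find
$$\epsilon\int\Theta\,\omega\ge\int\psi_t\psi_N\,\omega+\int\psi_tV'\omega-C\epsilon^4m.$$
The first integral on the right is $O(\epsilon^2m)$, by (\ref{vertical}) and (\ref{dissip}). The second equals $-\int\psi V'\omega_t=O(\epsilon^4m)$. Thus
\begin{equation}\label{force}
\int\Theta\,\omega\ge-C\epsilon m.
\end{equation}
The remaining steps show that $m^{-1}\int\Theta\,\omega$ has a negative upper limit.

\medskip
{\it Step 3: typical points.} Let $\mathbb P_\epsilon$ be the probability measure $m^{-1}\rho\,\omega\,dp$ on $\R\times H$. We say that a family of functions $Y_\epsilon\ge0$ is {\it negligible} if $\mathbb P_\epsilon(Y_\epsilon>\eta)\to0$ as $\epsilon\to0$, for each $\eta>0$. Since $\rho\le1$, this is the case if $\int Y_\epsilon\,\omega=o(m)$. Set
$$\ell=\epsilon^{-9/8},\qquad T=\epsilon^{-5/4}.$$
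The following functions of $p=(t,x)$ are negligible, where $k$ is any positive integer:
\begin{equation}\label{list}
\begin{gathered}
x_N^{-1},\qquad w_N(p),\qquad\psi\big(t,x',(x_N-\ell)^+\big),\\
\sup_{|s|\le T}\int_{B(x,k)\cap H}|w(t+s,y)-w(t,y)|^2dy.
\end{gathered}
\end{equation}
For the first one, (\ref{line}) gives $\mathbb P_\epsilon(x_N\le R)\le\epsilon R$. For the second, use (\ref{vertical}). The integral of the third against $\omega$ is $e^{-\epsilon\ell}\int\psi\,\omega=o(m)$. The fourth is at most $T\int_{-T}^T\int_{B(x,k)\cap H}\psi_t^2(t+s,y)\,dy\,ds$, and $\omega$ changes by a bounded factor under these translations. By (\ref{dissip}), its integral against $\omega$ is at most $C_kT^2\epsilon^3m=C_k\epsilon^{1/2}m$.

The measures $\mathbb P_\epsilon$ are also concentrated near $A$. Considering a unit ball around a point of $\overline A$ nearest to $p$, we see that
$$\rho(p)^{1/2}\le C\int_{\{d<1\}}e^{-\mu|p-\tilde p|/2}\,d\tilde p.$$
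Since $\omega(p)\le e^{2\epsilon|p-\tilde p|}\omega(\tilde p)$, we get $\int\rho^{1/2}\omega\le C\int_{\{d<1\}}\omega\le Cm$ for small $\epsilon$. Hence
\begin{equation}\label{tight}
\mathbb P_\epsilon(d>R)\le Ce^{-\mu R/2}.
\end{equation}

Given a countable list of negligible families, call a sequence $(\epsilon_n,p_n)$ {\it typical} if $\epsilon_n\to0$, $d(p_n)$ is bounded, and $Y_{\epsilon_n}(p_n)\to0$ for each family in the list. We shall use the following principle twice.

\smallskip
\noindent$(*)$ {\it Let $\Phi$ be measurable, with $|\Phi|\le K\rho$. If $\limsup\Phi(p_n)\le0$ for all typical sequences, then $\limsup_{\epsilon\to0}m^{-1}\int\Phi\,\omega\le0$.}

\smallskip
\noindent Indeed, otherwise $\int(\Phi/\rho)\,d\mathbb P_{\epsilon_n}\ge2\eta>0$ for some $\epsilon_n\to0$, and then $\mathbb P_{\epsilon_n}(\Phi\ge\eta\rho)\ge\eta/K$. By (\ref{tight}), there is $R$ such that the set $\{\Phi\ge\eta\rho,\ d\le R\}$ has probability at least $\eta/(2K)$. If $Y^1_\epsilon,Y^2_\epsilon,\ldots$ is the list, then $\sum_j2^{-j}\min(1,Y^j_\epsilon)$ is negligible. So we can choose a typical sequence in that set. It satisfies $\Phi(p_n)\ge\eta e^{-\mu R}$, a contradiction.

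\medskip
{\it Step 4: typical limits are stable steady states.} Let $(\epsilon_n,p_n)$, with $p_n=(t_n,x_n)$, be typical for the list (\ref{list}), and let $\ell_n$, $T_n$ be the corresponding values of $\ell$, $T$. Along a subsequence, $w(p_n+\cdot)$ converges to an entire solution $U\ge z$ in $\R^N$. By the last family in (\ref{list}) and the gradient bound, $U$ does not depend on time and
\begin{equation}\label{frozen}
w(t_n+s,x_n+\cdot)\to U\ \hbox{ locally uniformly in }\R^N,\hbox{ uniformly for }|s|\le T_n.
\end{equation}
Since $d(p_n)$ is bounded, $U\ge z+\delta$ somewhere. So $U>z$ everywhere by the strong maximum principle. We claim that
\begin{equation}\label{stable}
Q(\phi):=\int_{\R^N}|\nabla\phi|^2-f'(U)\phi^2\ge0\quad\hbox{for all }\phi\in C^\infty_c(\R^N).
\end{equation}

We first bound $w_N$ from below. We have $w(p_n)\to U(0)>z$, whereas $w(t_n,x_n',(x_{n,N}-\ell_n)^+)\le z+o(1)$ by (\ref{list}). Hence $w_N(t_n,\cdot)\ge b/\ell_n$ at some point of the vertical segment joining these two points, with $b>0$ independent of $n$. As $D^2w$ is bounded, $w_N(t_n,\cdot)\ge b/(2\ell_n)$ in a ball $B_n\subset B(x_n,2\ell_n)$ whose radius and distance to $\partial H$ are at least $b'/\ell_n$, with $b'>0$ independent of $n$.

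The function $w_N\ge0$ is a bounded strong solution of $(\partial_t-\Delta)w_N=f'(w)w_N$. By comparison with the Dirichlet heat semigroup of $H$,
$$w_N(t_n+\ell_n,x)\ge\frac{b\,e^{-L\ell_n}}{2\ell_n}\int_{B_n}\frac{e^{-|x-y|^2/(4\ell_n)}}{(4\pi\ell_n)^{N/2}}\Big(1-e^{-x_Ny_N/\ell_n}\Big)\,dy.$$
For large $n$, the right-hand side is at least $e^{-C\ell_n}$ on $x_n+{\rm supp}\,\phi$.

Let $W_n(s,y)=w_N(t_n+s,x_n+y)$, which is positive for $s>0$. An integration by parts gives
\begin{align*}
\frac d{ds}\int_{\R^N}\phi^2\ln W_n&=\int_{\R^N}\phi^2|\nabla\ln W_n|^2-2\phi\nabla\phi\cdot\nabla\ln W_n+f'(w(t_n+s,x_n+\cdot))\,\phi^2\\
&\ge-Q(\phi)-o(1),
\end{align*}
uniformly for $s\in[\ell_n,T_n]$, by (\ref{frozen}). We integrate over this interval. Since $W_n$ is bounded from above,
$$(T_n-\ell_n)\big(-Q(\phi)-o(1)\big)\le C\ell_n\int_{\R^N}\phi^2.$$
As $\ell_n=o(T_n)$, this proves (\ref{stable}).

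\medskip
{\it Step 5: typical limits are one-dimensional.} For a $C^2$ function $h$, let
$$\kappa[h]=|\nabla h|^2|D^2h|^2-|D^2h\,\nabla h|^2.$$
Where $\nabla h\neq0$, this equals $|\nabla h|^4\,|D(\nabla h/|\nabla h|)|^2$. Since $\kappa[V]=0$, (\ref{decay}) gives $0\le\kappa[w]\le C\rho$.

The inequality of Sternberg and Zumbrun \cite{sz}, which is obtained by testing (\ref{stable}) with $|\nabla U|\phi$, states that a stable solution $U$ satisfies
$$\int_{\{\nabla U\neq0\}}\big(|D^2U|^2-\big|\nabla|\nabla U|\big|^2\big)\phi^2\le\int_{\R^N}|\nabla U|^2|\nabla\phi|^2.$$
Hence the limits in Step~4 satisfy $\int_{B_R}\kappa[U]\le C_0R^{-2}\int_{B_{2R}}|\nabla U|^2$ for all $R>0$, with $C_0$ depending only on $\sup|\nabla w|$. For fixed $R$, we may thus apply $(*)$ to
$$\Phi(t,x)=\mathbf 1_{\{x_N>2R\}}\Big(\int_{B_R}\kappa[w](t,x+y)\,dy-\frac{C_0}{R^2}\int_{B_{2R}}|\nabla\psi|^2(t,x+y)\,dy\Big).$$
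If $|h|\le C\rho$, then, uniformly for $|y|\le2R$,
$$\int_{\{x_N>2R\}}h(t,x+y)\,\omega(t,x)\,dt\,dx=\int h\,\omega+o(m)\quad\hbox{as }\epsilon\to0,$$
because translating by $y$ changes $\omega$ by a factor $1+O(\epsilon R)$, and $\mathbb P_\epsilon(x_N\le4R)\to0$. Therefore
$$|B_R|\,\limsup_{\epsilon\to0}\frac1m\int\kappa[w]\,\omega\le\frac{C\,|B_{2R}|}{R^2},$$
with $C$ independent of $R$. Letting $R\to+\infty$, we obtain $\int\kappa[w]\,\omega=o(m)$.

It follows that the functions $\int_{B(x,k)\cap H}\kappa[w](t,y)\,dy$ are negligible. We add them to the list (\ref{list}). For sequences which are typical for the enlarged list, the limit $U$ satisfies $\kappa[U]=0$ in $\R^N$.

If $U$ is not constant, $\nabla U/|\nabla U|$ is then equal to a constant vector $e$ in some ball. The derivatives of $U$ orthogonal to $e$ solve the linearized equation and vanish in that ball. By unique continuation they vanish everywhere, and $U=U_0(x\cdot e)$.

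The profile $U_0$ is monotone. Indeed, (\ref{stable}), applied with wide cut-offs in the other variables, shows that the corresponding quadratic form $Q_0$ on $\R$ is nonnegative. Let $\phi_R=\phi(\cdot/R)$, where $\phi$ is a cut-off equal to $1$ near $0$. Then $Q_0(|U_0'|\phi_R)=\int_\R(U_0')^2(\phi_R')^2\to0$ as $R\to+\infty$. By the Cauchy--Schwarz inequality for $Q_0$, the function $|U_0'|$ solves the linearized equation. It is nonnegative and nontrivial, hence positive.

\medskip
{\it Step 6: conclusion.} Let $U$ be a limit along a sequence which is typical for the enlarged list, and set $\zeta=\sup U\in(z,M]$. By Step~5, $U$ is either constant, or one-dimensional and monotone. In both cases
$$f(\zeta)=0,\qquad\tfrac12|\nabla U|^2+F(U)=F(\zeta),$$
and $U$ is arbitrarily close to $\zeta$ on arbitrarily large balls. The same is then true of $w$ at suitable times. By Lemma~\ref{seeds} and (\ref{noseed}), $F(\zeta)\le F(z)$.

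The zeroes of $f$ in $(z,M]$ form a compact set, on which $F\ne F(z)$ by (\ref{h3}). So there is $\gamma>0$, independent of the sequence, such that $F(\zeta)\le F(z)-\gamma$. Since $w_N(p_n)\to0$, we get
$$\lim_{n\to+\infty}\Theta(p_n)\le F(U(0))-F(z)\le F(\zeta)-F(z)\le-\gamma.$$
We can therefore apply $(*)$ to $\Phi=\Theta+\gamma\rho$, and find
$$\limsup_{\epsilon\to0}\frac1m\int\Theta\,\omega\le-\gamma.$$
This contradicts (\ref{force}) and ends the proof of Theorem~\ref{liouville}.\hfill$\Box$

\section{The dynamical systems' approach}\label{sec4}

We finally describe the global dynamics, in the language of trajectory attractors used in \cite{eh}. For $M\ge0$, let $K_M^+$ be the set of solutions of (\ref{eq}) in $(0,+\infty)\times H$ with $0\le u\le M$. It is endowed with the topology of $C^{1,2}_{loc}((0,+\infty)\times\overline H)$, for which it is compact by parabolic estimates. The translations $T_hu=u(\cdot+h,\cdot)$, $h\ge0$, form a continuous semi-flow on $K_M^+$.

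\begin{theo}\label{th4}
Assume {\rm(A)} and $K_M^+\neq\emptyset$. Then $(T_h,K_M^+)$ has a global attractor $A_{tr}$. It consists of the equilibria $V_z$, with $z\in Z_f\cap[0,M]$, and of the restrictions to $t>0$ of the entire solutions $w\le M$ which connect one of them to a strictly larger one. Every trajectory converges to an equilibrium, and there is no homoclinic orbit and no heteroclinic cycle.
\end{theo}

\noindent{\bf Proof.} By compactness, the global attractor is $A_{tr}=\bigcap_{h\ge0}T_hK_M^+$. It contains the restriction of every entire solution $w\le M$. Conversely, an element of $A_{tr}$ extends, for each $n$, to a solution for $t>-n$ with values in $[0,M]$. A limit of these extensions is an entire solution. The statement is thus a consequence of Theorems~\ref{th1} and~\ref{th2}.\hfill$\Box$

\medskip
\noindent{\bf Proof of Theorem~\ref{th2}.} The limit $V_{z^+}$ is given by Theorem~\ref{th1}. Let $\mathcal L$ be the set of limits of $w(\cdot+t_n,\cdot)$ with $t_n\to-\infty$. Suppose that a seed $v$ satisfies $v\prec\tilde w(t_0,\cdot)$ for some $\tilde w\in\mathcal L$. Then $v\le w(s_n,\cdot)$ for a sequence $s_n\to-\infty$. Hence $w(t,\cdot)\ge S(t-s_n)v$ for each $t$ and all large $n$, and Lemma~\ref{spread} yields
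\begin{equation}\label{back}
w\ge V_{\zeta(v)}\ \hbox{ in }\R\times H.
\end{equation}
In particular (P) holds, and $\mathcal L=\{V_{z^-}\}$ for some $z^-\in Z_f$, by Proposition~\ref{criterion}.

Let us check that $w\ge V_{z^-}$. We may assume that $z^->0$. For $0\le a<z^-$, Lemma~\ref{seeds} gives a seed $v$ with $a<\max v<z^-$. After an upward translation, $v\prec V_{z^-}$. Then (\ref{back}) holds with $a<\zeta(v)\le z^-$. Letting $a\to z^-$ and using (\ref{closed}), we get $w\ge V_{z^-}$. Consequently $z^+\ge z^-$.

Lastly, if $w\not\equiv V_{z^-}$, Theorem~\ref{liouville} gives a seed $v$ with $\max v>z^-$ which is below $w$ at some time. By Lemma~\ref{spread}, $z^+\ge\zeta(v)>z^-$.\hfill$\Box$

\begin{rem}{\rm The flow is thus gradient-like although the energy may be infinite. Each non-stationary entire solution raises the level $z\in Z_f$. By Lemma~\ref{spread} this change is irreversible, and by Theorem~\ref{liouville} it can be detected at a finite time on a single ball.}
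\end{rem}

\end{document}
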